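\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}
\title[Thinness in $\mathrm{O}(4,1)$ is undecidable]{Thinness in $\mathrm{O}(4,1)$ is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\geq4$ no algorithm can decide whether finitely many matrices in $\Or(n,1;\Z)$ generate a thin or an arithmetic group. Consequently, no method of certifying thinness can succeed for all finitely generated thin subgroups, already in five variables. We also show that $\Or(4,1;\Z)$ has a finitely generated subgroup with unsolvable membership problem, and that one of its finite index subgroups has a finitely generated maximal subgroup of infinite index. All three statements fail in fewer variables. They are deduced from the construction of a lattice in $\Or(4,1)$ that maps onto a product of two free groups in such a way that the preimage of the diagonal is finitely generated.
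\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a non-degenerate integral quadratic form and let $\Or(q,\Z)$ be its group of integral isometries. For the form
\[
q_n=x_1^2+\dots+x_n^2-x_0^2
\]
we write $\Or(n,1;\Z)$. Monodromy representations produce subgroups of $\Or(q,\Z)$ that are known only through a list of generators. The classical example is the hypergeometric group $\Gamma(f,g)$, generated by the companion matrices of two coprime products $f,g$ of cyclotomic polynomials of the same degree. It preserves a quadratic form whenever $f(0)=-g(0)$, see~\cite{BH}. Sarnak~\cite{Sa} asked on which side of the following dichotomy such groups lie.

\begin{defn}
We call a subgroup of $\Or(q,\Z)$ Zariski dense if its Zariski closure contains $\SO(q)$. A Zariski dense subgroup is arithmetic if its index in $\Or(q,\Z)$ is finite, and thin otherwise.
\end{defn}

If a finitely generated subgroup is arithmetic, coset enumeration will eventually confirm this. Thinness requires a certificate of some kind. Brav and Thomas~\cite{BT} introduced ping-pong tables made of convex cones, and these have been developed further in~\cite{BDN,BN,RTTW}. For forms of signature $(n,1)$, Fuchs--Meiri--Sarnak~\cite{FMS} found a different certificate, based on hyperbolic reflection groups. Among the 17 hypergeometric groups of type $\Or(4,1)$, their certificate applies to 7, and Bajpai--Nitsche~\cite{BN} proved the thinness of 9 more by ping-pong.

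One would like to replace these case by case arguments with a general procedure. It is pointed out in the introduction of~\cite{FMS} that thinness is easy to decide for forms in three variables, whereas no algorithm is known for five or more variables. In this article we show that no such algorithm exists.

The usual source of undecidability in matrix groups is Mihailova's construction~\cite{Mih} of subgroups of $F_k\times F_k$, where $F_k$ is the free group of rank $k\geq2$. It is not directly available in signature $(n,1)$, because a discrete subgroup of $\Or(n,1)$ cannot even contain $F_2\times\Z$. For abstract word hyperbolic groups, undecidability results follow from the construction of Rips~\cite{Ri,BMS}, but that construction does not produce lattices.

It is known that the subgroups of lattices in $\Or(n,1)$ become more complicated from $n=4$ on. The group $\Or(4,1;\Z)$ has finitely generated subgroups that are not finitely presented~\cite{KPV} and ones that are not separable~\cite{Su}, and it virtually maps onto $\Z$ with finitely generated kernel~\cite{JNW,BM}. To our knowledge, however, no lattice in any $\Or(n,1)$ was known to have an unsolvable membership problem or finite index problem.

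\subsection{Results}
Our main theorem lets $F_k\times F_k$ enter as a quotient instead of a subgroup. We write $\Delta$ for the diagonal in a product of two copies of a group.

\begin{thm}\label{thm:main}
Let $k\geq2$. Every finite index subgroup of $\Or(4,1;\Z)$ contains a finite index subgroup $\Lambda$ with an epimorphism
\[
\pi\colon\Lambda\longrightarrow F_k\times F_k
\]
such that $\pi^{-1}(\Delta)$ is finitely generated.
\end{thm}

This turns group presentations into lists of integral $5\times5$ matrices. Fix a finite generating set of $\pi^{-1}(\Delta)$, a basis $y_1,\dots,y_k$ of $F_k$, and matrices $Y_i\in\Lambda$ with $\pi(Y_i)=(y_i,1)$. For a finite set of words $R\subset F_k$ put
\[
Q_R=\langle y_1,\dots,y_k\mid R\rangle,\qquad
\Gamma_R=\big\langle\pi^{-1}(\Delta),\ r(Y_1,\dots,Y_k)\ \ (r\in R)\big\rangle .
\]

\begin{cor}\label{cor:index}
The group $\Gamma_R$ is finitely generated and Zariski dense, and $[\Lambda:\Gamma_R]=|Q_R|$. In particular, $\Gamma_R$ is thin if and only if $Q_R$ is infinite.
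\end{cor}
\begin{proof}
The subgroups of $F_k\times F_k$ that contain $\Delta$ are the groups $M_N=\{(u,v)\mid uv^{-1}\in N\}$, where $N$ is normal in $F_k$, and the index of $M_N$ is $[F_k:N]$. Since $\Gamma_R$ contains $\pi^{-1}(\Delta)$,
\begin{equation}\label{eq:preimage}
\Gamma_R=\pi^{-1}(M_N),\qquad N=\ker(F_k\to Q_R).
\end{equation}
This gives the index. The kernel of $\pi$ is infinite, because $\Lambda$ contains $\Z^3$ and $F_k\times F_k$ does not. An infinite normal subgroup of a lattice in $\Or(4,1)$ is Zariski dense by the Borel density theorem.
\end{proof}

\begin{thm}\label{thm:undecidable}
Let $q=q_n$ with $n\geq4$, or let $q$ be any integral quadratic form of signature $(n,1)$ with $n\geq7$. Then

\begin{itemize}
\item no algorithm decides, for a finite subset of $\Or(q,\Z)$ that generates a Zariski dense subgroup, whether this subgroup is thin or arithmetic, and
\item the finite subsets that generate a thin subgroup are not recursively enumerable.
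\end{itemize}
\end{thm}
\begin{proof}
The Adian--Rabin construction (see~\cite[Sec.~3]{Mil}) gives a number $k$ and a computable sequence of finite sets $R_i\subset F_k$ such that every $Q_{R_i}$ is either trivial or infinite, and such that $\{i\mid Q_{R_i}=1\}$ is recursively enumerable but not recursive. It therefore suffices to compute from $R$ the generators of a group that is arithmetic when $Q_R$ is trivial and thin when $Q_R$ is infinite. For $n=4$ we take $\Gamma_R$.

Let $n\geq5$. Over $\Q$, the form $q$ has $q_4$ as an orthogonal summand. For $n\geq7$ this holds because a non-degenerate rational form in at least four variables represents every non-zero rational number that it represents over $\R$. Hence a finite index subgroup of $\Or(4,1;\Z)$ embeds into $\Or(q,\Z)$ as a lattice of a totally geodesic subspace. By Bergeron--Haglund--Wise~\cite{BHW}, an arithmetic lattice in $\Or(n,1)$ that is defined by a quadratic form virtually retracts onto its geometrically finite subgroups. Together with Theorem~\ref{thm:main}, this gives a group $\Lambda$ as above, a finite index subgroup $L\leq\Or(q,\Z)$ containing it, and a retraction $\rho\colon L\to\Lambda$.

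Choose a finite set $K\subset\ker\rho$ with $L=\langle\Lambda,K\rangle$. As $\ker\rho$ is an infinite normal subgroup of a lattice, we may enlarge $K$ so that $\langle K\rangle$ is Zariski dense. If $Q_R$ is trivial, then $\langle\Gamma_R,K\rangle=L$. If $Q_R$ is infinite, then $\langle\Gamma_R,K\rangle$ lies in the infinite index subgroup $\rho^{-1}(\Gamma_R)$.
\end{proof}

By the second assertion, every sound notion of a thinness certificate that can be checked by a computer misses some finitely generated thin subgroup of $\Or(4,1;\Z)$.

\begin{cor}\label{cor:further}
\leavevmode
\begin{enumerate}
\item For $n\geq4$, the group $\Or(n,1;\Z)$ has a finitely generated subgroup with unsolvable membership problem. Its distortion is not bounded by any recursive function.
\item Some finite index subgroup $\Lambda\leq\Or(4,1;\Z)$ has a finitely generated maximal subgroup of infinite index. This thin group surjects onto every finite quotient of $\Lambda$.
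\end{enumerate}
\end{cor}
\begin{proof}
By~\eqref{eq:preimage}, a matrix $w(Y_1,\dots,Y_k)$ lies in $\Gamma_R$ if and only if $w=1$ in $Q_R$. For (1) choose $Q_R$ with unsolvable word problem. A recursive bound on the distortion would solve the membership problem. For (2) choose $Q_R$ infinite and simple, for example Thompson's group $T$, see~\cite{CFP}. The subgroups between $\Gamma_R$ and $\Lambda$ correspond to the normal subgroups of $Q_R$.
\end{proof}

\begin{rmk}
The bound $n\geq4$ is optimal. For lattices in $\Or(3,1)$ the membership problem is solvable~\cite{FW}, and maximal subgroups of infinite index are never finitely generated~\cite{GSS}. Thinness is decidable as well. Indeed, a finitely generated subgroup $\Gamma$ of infinite index in a torsion-free lattice is a virtual fibre or geometrically finite, and in the second case a suitable free product $\Gamma\ast\Z$ is a virtual retract; see~\cite{AFW} for these results. In both cases some finite index subgroup $L$ of the lattice has an epimorphism onto $\Z$ that kills $\Gamma\cap L$. One can search for such a map in parallel with coset enumeration. The same argument works in $\Or(2,1)$.
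\end{rmk}

\begin{rmk}
Theorem~\ref{thm:undecidable} concerns arbitrary finite lists of generators. It does not show that thinness is undecidable within the class of hypergeometric groups, and it says nothing about signature $(3,2)$.
\end{rmk}

The rest of the article proves Theorem~\ref{thm:main}. Finite generation will come from a height function with connected descending links, as in the Morse theory of Bestvina--Brady~\cite{BB}. For right-angled Coxeter groups and maps to $\Z$, this method was developed by Jankiewicz--Norin--Wise~\cite{JNW}. Our descending links remain connected when a few of their vertices are removed. We spend these spare vertices to pass from $\Z$ to a virtually free group, in a way modelled on the relations of Rips.

\section{The reflection setup}\label{sec:setup}

We work in the upper half-space model of $\mathbb{H}^4$, with boundary $\R^3\cup\{\infty\}$. Let $V_0$ and $V_1$ be the sets of points of $\Z^3$ with even and odd coordinate sum. Let $C=\Z^3+(\frac12,\frac12,\frac12)$ be the set of centres of the unit cubes, and put $V=V_0\cup V_1\cup C$. Around each $v\in V$ we draw the sphere of radius $r_v$, where
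\[
r_v^2=\tfrac12\quad(v\in\Z^3),\qquad r_v^2=\tfrac14\quad(v\in C),
\]
and we denote by $s_v$ the reflection of $\mathbb{H}^4$ in the hemisphere above it.

Call two points of $V$ \emph{adjacent} if they are points of $\Z^3$ at distance $1$, or if they are the centre and a vertex of a unit cube. The spheres around adjacent points $u,v$ are orthogonal, since $|u-v|^2=r_u^2+r_v^2$. All other pairs of distinct points satisfy $|u-v|\geq r_u+r_v$. Hence the region $\Pi$ above all the hemispheres is a right-angled Coxeter polyhedron, and the reflections generate the discrete group
\[
W=\big\langle s_v\ (v\in V)\ \big|\ s_v^2=1,\ \ s_us_v=s_vs_u\text{ for adjacent }u,v\big\rangle
\]
with fundamental domain $\Pi$, see~\cite{Vi}. The group $P$ of translations by $6\Z^3$ preserves $\Pi$, so $W$ and $P$ generate a discrete group
\[
G=W\rtimes P.
\]

\begin{lem}\label{lem:lattice}
In suitable coordinates, $G$ is commensurable with $\Or(4,1;\Z)$.
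\end{lem}
\begin{proof}
For $x\in[0,\frac12]^3$ and $c=(\frac12,\frac12,\frac12)$ we have $|x|^2+|x-c|^2\leq\frac34$, with equality only at the corners of this cube. By symmetry, the open balls bounded by our spheres cover $\R^3\setminus\frac12\Z^3$. The part of $\Pi$ above $[0,6]^3$ is therefore a polyhedron with finitely many sides and finitely many points at infinity. So it has finite volume, and $G$ is a lattice.

The form $q(t,x,t')=|x|^2-tt'$ on $\Q\times\Q^3\times\Q$ is rationally equivalent to $q_4$. Let $b(e,e')=q(e+e')-q(e)-q(e')$. In the corresponding hyperboloid model, $s_v$ is the reflection $e\mapsto e-b(e,e_v)e_v/q(e_v)$ in the vector $e_v=(1,v,|v|^2-r_v^2)$, and $P$ permutes these vectors. The numbers
\[
\frac{b(e_u,e_v)}{q(e_v)}=\frac{r_u^2+r_v^2-|u-v|^2}{r_v^2}\qquad(u,v\in V)
\]
are integers. Thus $G$ preserves the $\Z$-span of the $e_v$, which is a lattice in $\Q^5$. Having finite covolume, $G$ is of finite index in the orthogonal group of this lattice.
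\end{proof}

We now write $(x,y,z)$ for the coordinates on $\Z^3$ and split each of $V_0,V_1$ into two \emph{halves}:
\begin{align*}
A_0&=\{v\in V_0\mid x\text{ even}\}, & B_0&=\{v\in V_0\mid x\text{ odd}\},\\
A_1&=\{v\in V_1\mid y\text{ even}\}, & B_1&=\{v\in V_1\mid y\text{ odd}\}.
\end{align*}
A \emph{class} is a coset of $6\Z^3$ in $\Z^3$. Every half is a union of $54$ classes. We call a subset of $V_i$ \emph{large} if it is a half of $V_i$, or a half with one class removed.

\begin{lem}\label{lem:connected}
Let $D_0\subset V_0$ and $D_1\subset V_1$ be large. Then $D_0\cup D_1$ is connected with respect to adjacency, and every point of $V$ is adjacent to a point of $D_0\cup D_1$.
\end{lem}
\begin{proof}
After a translation by a vector $(i,j,i+j)$ we may assume that $D_0\subset A_0$ and $D_1\subset A_1$. The set $A_0\cup A_1$ is the union of the lines
\begin{align*}
&\{x\}\times\{y\}\times\Z && (x,y\text{ even}),\\
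&\Z\times\{y\}\times\{z\} && (y,z\text{ even}),\\
&\{x\}\times\Z\times\{z\} && (x\text{ even},\ z\text{ odd}).
\end{align*}
We call the lines of the first kind \emph{columns}. Any two consecutive horizontal layers of $A_0\cup A_1$ form a connected set, because each line in one of them is joined to each line in the other by an edge of a column.

At most one class has been removed from $A_0$ and at most one from $A_1$. So there are two consecutive residues of $z$ modulo $6$ whose layers contain no removed point. They form a family of connected slabs, repeating with period $6$. Modulo $6$ there are nine columns, so some column contains no removed point. This column joins all the slabs, which therefore lie in one component $Z$ of $D_0\cup D_1$.

Let $v\in D_0\cup D_1$ lie on a column, between two consecutive slabs. The part of the column between these slabs contains at most one point of each class. If at most one of its points is removed, then $v$ is joined along the column to one of the two slabs. If two are removed, then every removed point lies on a column congruent to that of $v$ modulo $6$. In this case the horizontal line through $v$ leads, by two steps inside $D_0\cup D_1$, to a column without removed points. In both cases $v\in Z$.

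A point of $D_0\cup D_1$ that is not on a column has two neighbours on columns. They lie in the same set $V_i$ and in different classes, so they are not both removed. Hence $Z=D_0\cup D_1$.

For the second assertion let $u\in V_0$, and replace $D_0$ with the half that contains $u$. By connectivity $u$ has a neighbour in $D_0\cup D_1$, and this neighbour must lie in $D_1$. The case $u\in V_1$ is symmetric. Finally, a point of $C$ has two neighbours in every half, and they lie in different classes.
\end{proof}

\section{Construction}\label{sec:construction}

Let
\[
F=\langle a,b\mid a^3,b^3\rangle,\qquad m=54,\qquad \ell=4m+1,\qquad I=\{0,1,\dots,\ell\}.
\]
We define involutions $\mu,\nu_1,\dots,\nu_m$ of the set $I\times F$. The involution $\mu$ exchanges
\[
(2i,g)\longleftrightarrow(2i+1,g)\qquad(0\leq i\leq2m).
\]
The involution $\nu_j$ fixes $(2j,g)$ and $(2(m+j),g)$, and it exchanges
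\begin{align*}
(2i-1,g)&\longleftrightarrow(2i,g)\qquad(1\leq i\leq2m,\ \ i\neq j,\,m+j),\\
(0,g)&\longleftrightarrow(2j-1,\ a^{-1}g),\\
(\ell,g)&\longleftrightarrow(2(m+j)-1,\ b^{-1}g).
\end{align*}
One should think of $I\times\{g\}$ as a path. Consecutive points on it are exchanged alternately by $\mu$ and by all but one of the $\nu_j$. The omitted $\nu_j$ are used to attach the two ends of each path to other paths. These involutions generate a transitive group of permutations of $I\times F$, since they connect each path and join the path of $g$ to those of $a^{-1}g$ and $b^{-1}g$.

Define involutions $\mu',\nu_1',\dots,\nu_m'$ of $F\times I$ by the same rules, with $ga^{-1}$ and $gb^{-1}$ in place of $a^{-1}g$ and $b^{-1}g$. Both families act on
\[
\Omega=I\times F\times I,
\]
the first through the first two coordinates and the second through the last two. An involution of the first family changes $p$ in $(p,g,p')$ and multiplies $g$ on the left by an element that depends only on $p$. The second family does the same with $p'$ and on the right. Hence the two families commute with each other.

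Number the classes in $B_0$, and those in $B_1$, from $1$ to $m$. We let $s_v$ act on $\Omega$ as
\[
\begin{array}{ll@{\qquad}ll}
\mu & \text{if }v\in A_0, & \nu_j & \text{if $v$ is in the $j$-th class of }B_0,\\
\mu' & \text{if }v\in A_1, & \nu_j' & \text{if $v$ is in the $j$-th class of }B_1.
\end{array}
\]
The reflections $s_v$ with $v\in C$, and the group $P$, act trivially. Adjacent points of $\Z^3$ never lie in the same $V_i$, and the assignment is $P$-invariant. So we obtain an action of $G$ on $\Omega$, and this action is transitive.

The action descends to the finite set $I\times I$. Let $G_1$ be the stabilizer of $(0,0)$. The actions on $I\times F$ and $F\times I$ give homomorphisms $\varphi,\psi\colon G_1\to F$ with
\[
\gamma\cdot(0,g,0)=\big(0,\ \varphi(\gamma)\,g\,\psi(\gamma)^{-1},\ 0\big)\qquad(\gamma\in G_1).
\]
By transitivity on $I\times F$, every pair $(g,1)$ is the image under $(\varphi,\psi)$ of a word in the $s_v$, $v\in V_0$, that lies in $G_1$. Likewise every pair $(1,g)$ is in the image. Thus
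\[
\pi_1=(\varphi,\psi)\colon G_1\longrightarrow F\times F
\]
is an epimorphism, and $E=\pi_1^{-1}(\Delta)$ is the stabilizer in $G$ of the point $\omega_0=(0,1,0)$.

\section{Verification}\label{sec:verification}

We show that $E$ is finitely generated, and then deduce Theorem~\ref{thm:main}.

\subsection{The height function}
Every $g\in F$ is represented by a unique word in the letters $a,b$, without inverses, that contains neither $aaa$ nor $bbb$. Let $|g|$ be its length. Its \emph{syllables} are its maximal subwords consisting of a single repeated letter. For $\omega=(p,g,p')\in\Omega$ define
\[
h(\omega)=(\ell+1)\,|g|+d+d',
\]
where $d=\ell-p$ if $g$ begins with $b$ and $d=p$ otherwise, and where $d'=\ell-p'$ if $g$ ends with $b$ and $d'=p'$ otherwise. The sets $\Omega_t=\{\omega\mid h(\omega)<t\}$ are finite. Call $\omega$ \emph{long} if $g$ has at least three syllables. All but finitely many points are long.

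\begin{lem}\label{lem:height}
Let $\omega\in\Omega$ be long.
\begin{enumerate}
\item For adjacent $u,v\in V$ we have $h(s_us_v\omega)-h(s_u\omega)=h(s_v\omega)-h(\omega)$.
\item There are large sets $D_0\subset V_0$ and $D_1\subset V_1$ such that $h(s_v\omega)<h(\omega)$ for all $v\in D_0\cup D_1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is clear if $u$ or $v$ lies in $C$. Otherwise, as the identity is symmetric in $u$ and $v$, we may assume that $u\in V_0$ and $v\in V_1$. Write $g=g_1g_2g_3$, where $g_1$ and $g_3$ are the first and the last syllable, so that $g_2\neq1$. The reflection $s_u$ multiplies $g$ on the left by some $c\in\{1,a^{\pm1},b^{\pm1}\}$, and $s_v$ multiplies it on the right by some $c'$ from the same set. The word for $cgc'$ is the concatenation of the words for $cg_1$, $g_2$ and $g_3c'$. So the two changes of $|g|$ add up, $s_u$ does not affect $d'$, and $s_v$ does not affect $d$.

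(2) Suppose that $g$ begins with $a$. If $p>0$, let $D_0$ be the set of $v\in V_0$ for which $s_v$ sends $(p,g)$ to $(p-1,g)$. This is $A_0$ for odd $p$, and $B_0$ with one class removed for even $p$. These reflections lower $h$ by $1$. If $p=0$, let $D_0=B_0$. These reflections replace $g$ with $a^{-1}g$, so they lower $(\ell+1)|g|$ by $\ell+1$ and raise $d$ by at most $\ell$.

Suppose that $g$ begins with $b$. If $p<\ell$, we take the $v\in V_0$ for which $s_v$ sends $(p,g)$ to $(p+1,g)$, and if $p=\ell$, we take $D_0=B_0$. The same reasoning applies. The set $D_1$ is found in the same way from $p'$ and the last letter of $g$.
\end{proof}

For each long $\omega$ we fix a set $D(\omega)=D_0\cup D_1$ as in Lemma~\ref{lem:height}. It is $P$-invariant.

\subsection{Finite generation}

\begin{prop}\label{prop:fg}
The group $E$ is finitely generated.
\end{prop}
\begin{proof}
Fix an integer $t_0$ such that $\Omega_{t_0}$ contains all points that are not long. For $\omega\in\Omega_{t_0}$ choose $\gamma_\omega\in G$ with $\gamma_\omega\omega_0=\omega$, taking $\gamma_{\omega_0}=1$. Let $E'\leq E$ be generated by the subgroups $\gamma_\omega^{-1}P\gamma_\omega$ with $\omega\in\Omega_{t_0}$, together with the elements
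\[
\gamma_{s_v\omega}^{-1}\,s_v\,\gamma_\omega\qquad(\omega,\ s_v\omega\in\Omega_{t_0}),
\]
where $v$ runs through representatives of the finitely many $P$-orbits in $V$. The group $E'$ is finitely generated. We will construct a $G$-equivariant map $\sigma\colon\Omega\to G/E'$ with $\sigma(\omega_0)=E'$. Then $E$ fixes the coset $E'$, and so $E=E'$.

Call a map $\sigma\colon\Omega_t\to G/E'$ \emph{compatible} if all its values are fixed by $P$ and
\begin{equation}\label{eq:compatible}
s_u\,\sigma(\omega)=\sigma(s_u\omega)\qquad\text{whenever }u\in V\text{ and }\omega,\,s_u\omega\in\Omega_t .
\end{equation}
The map $\sigma(\omega)=\gamma_\omega E'$ is compatible on $\Omega_{t_0}$. Indeed, by the definition of $E'$ its values are fixed by $P$ and~\eqref{eq:compatible} holds for the chosen representatives. It then holds for their $P$-translates, since $P$ acts trivially on $\Omega$.

Let $t\geq t_0$ and let $\sigma$ be compatible on $\Omega_t$. We extend it to $\Omega_{t+1}$. A point $\omega$ with $h(\omega)=t$ is long, and we set
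\[
\sigma(\omega)=s_v\,\sigma(s_v\omega)\qquad\text{for }v\in D(\omega).
\]

\emph{This does not depend on $v$.} By Lemma~\ref{lem:connected} it suffices to compare adjacent $u,v\in D(\omega)$. By Lemma~\ref{lem:height} the points $s_u\omega$, $s_v\omega$ and $s_us_v\omega=s_vs_u\omega$ lie in $\Omega_t$. Hence
\[
s_u\,\sigma(s_u\omega)=s_us_v\,\sigma(s_vs_u\omega)=s_vs_u\,\sigma(s_us_v\omega)=s_v\,\sigma(s_v\omega).
\]

\emph{The value $\sigma(\omega)$ is fixed by $P$.} Let $\tau\in P$ and $v\in D(\omega)$. Then $w=\tau(v)$ lies in $D(\omega)$, and we have $\tau s_v=s_w\tau$ and $s_w\omega=s_v\omega$. Therefore
\[
\tau\,\sigma(\omega)=s_w\tau\,\sigma(s_v\omega)=s_w\,\sigma(s_w\omega)=\sigma(\omega).
\]

\emph{Equation~\eqref{eq:compatible} holds on $\Omega_{t+1}$.} As $s_u$ is an involution, we only have to treat the case $h(\omega)=t$ and $h(s_u\omega)\leq t$. By Lemma~\ref{lem:connected} there is $v\in D(\omega)$ adjacent to $u$. Lemma~\ref{lem:height} gives $h(s_v\omega)<t$ and $h(s_us_v\omega)<h(s_u\omega)\leq t$, so
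\[
s_u\,\sigma(\omega)=s_vs_u\,\sigma(s_v\omega)=s_v\,\sigma(s_vs_u\omega).
\]
If $h(s_u\omega)<t$, the right-hand side equals $\sigma(s_u\omega)$ by compatibility on $\Omega_t$. This proves~\eqref{eq:compatible} for every point of height $t$ and every reflection that lowers its height. If $h(s_u\omega)=t$, we apply this to the point $s_u\omega$ and the reflection $s_v$, and again the right-hand side equals $\sigma(s_u\omega)$.

By induction on $t$ we obtain a map on all of $\Omega$ that commutes with $P$ and with every $s_u$. It is therefore $G$-equivariant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\Lambda'$ be a finite index subgroup of $\Or(4,1;\Z)$. By Lemma~\ref{lem:lattice}, the group $G_2=G_1\cap\Lambda'$ has finite index in both $G_1$ and $\Lambda'$. Hence $\pi_1(G_2)$ has finite index in $F\times F$. Since $F$ is virtually a non-abelian free group, $\pi_1(G_2)$ contains $F'\times F'$ for some free subgroup $F'\leq F$ of finite index and of rank $k'\geq k$. Put
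\[
\Lambda=G_2\cap\pi_1^{-1}(F'\times F').
\]
This group has finite index in $\Lambda'$, and $\pi_1$ maps it onto $F'\times F'$. The preimage of the diagonal in $\Lambda$ is $E\cap\Lambda$. It has finite index in $E$, so it is finitely generated by Proposition~\ref{prop:fg}.

Finally, choose a basis $y_1,\dots,y_{k'}$ of $F'$, let $\kappa\colon F'\to F_k$ be the epimorphism that kills the $y_i$ with $i>k$, and set $\pi=(\kappa\times\kappa)\circ\pi_1|_\Lambda$. The preimage of the diagonal under $\kappa\times\kappa$ is generated by the diagonal of $F'\times F'$ and the pairs $(y_i,1)$ with $i>k$. Thus $\pi^{-1}(\Delta)$ is generated by $E\cap\Lambda$ and $k'-k$ further elements. \qed

\begin{thebibliography}{99}

\bibitem{AFW} M.~Aschenbrenner, S.~Friedl, and H.~Wilton. \emph{3-manifold groups}. EMS Series of Lectures in Mathematics, European Mathematical Society, 2015.

\bibitem{BDN} J.~Bajpai, D.~Dona, and M.~Nitsche. Thin monodromy in $\mathrm{Sp}(4)$ and $\mathrm{Sp}(6)$. arXiv:2112.12111.

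\bibitem{BN} J.~Bajpai and M.~Nitsche. Thin monodromy in $\mathrm{O}(5)$. arXiv:2204.11770.

\bibitem{BM} L.~Battista and B.~Martelli. Hyperbolic 4-manifolds with perfect circle-valued Morse functions. \emph{Trans. Amer. Math. Soc.}, 375, 2022.

\bibitem{BMS} G.~Baumslag, C.~F. Miller~III, and H.~Short. Unsolvable problems about small cancellation and word hyperbolic groups. \emph{Bull. London Math. Soc.}, 26:97--101, 1994.

\bibitem{BHW} N.~Bergeron, F.~Haglund, and D.~T. Wise. Hyperplane sections in arithmetic hyperbolic manifolds. \emph{J. London Math. Soc. (2)}, 83:431--448, 2011.

\bibitem{BB} M.~Bestvina and N.~Brady. Morse theory and finiteness properties of groups. \emph{Invent. Math.}, 129:445--470, 1997.

\bibitem{BH} F.~Beukers and G.~Heckman. Monodromy for the hypergeometric function ${}_nF_{n-1}$. \emph{Invent. Math.}, 95:325--354, 1989.

\bibitem{BT} C.~Brav and H.~Thomas. Thin monodromy in $\mathrm{Sp}(4)$. \emph{Compos. Math.}, 150:333--343, 2014.

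\bibitem{CFP} J.~W. Cannon, W.~J. Floyd, and W.~R. Parry. Introductory notes on Richard Thompson's groups. \emph{Enseign. Math. (2)}, 42:215--256, 1996.

\bibitem{FW} S.~Friedl and H.~Wilton. The membership problem for 3-manifold groups is solvable. \emph{Algebr. Geom. Topol.}, 16:1827--1850, 2016.

\bibitem{FMS} E.~Fuchs, C.~Meiri, and P.~Sarnak. Hyperbolic monodromy groups for the hypergeometric equation and Cartan involutions. \emph{J. Eur. Math. Soc.}, 16:1617--1671, 2014.

\bibitem{GSS} Y.~Glasner, J.~Souto, and P.~Storm. Finitely generated subgroups of lattices in $\mathrm{PSL}_2\mathbb{C}$. \emph{Proc. Amer. Math. Soc.}, 138:2667--2676, 2010.

\bibitem{JNW} K.~Jankiewicz, S.~Norin, and D.~T. Wise. Virtually fibering right-angled Coxeter groups. \emph{J. Inst. Math. Jussieu}, 20:957--987, 2021.

\bibitem{KPV} M.~Kapovich, L.~Potyagailo, and E.~Vinberg. Noncoherence of some lattices in $\mathrm{Isom}(\mathbb{H}^n)$. \emph{Geom. Topol. Monogr.}, 14:335--351, 2008.

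\bibitem{Mih} K.~A. Mihailova. The occurrence problem for direct products of groups. \emph{Dokl. Akad. Nauk SSSR}, 119:1103--1105, 1958.

\bibitem{Mil} C.~F. Miller~III. Decision problems for groups: survey and reflections. In \emph{Algorithms and classification in combinatorial group theory}, MSRI Publ. 23, pages 1--59. Springer, 1992.

\bibitem{RTTW} J.~M. Riestenberg, D.~Taha, S.~Trettel, and A.~Wienhard. Resolving thinness of degree-six symplectic hypergeometric monodromy groups. arXiv:2605.25935.

\bibitem{Ri} E.~Rips. Subgroups of small cancellation groups. \emph{Bull. London Math. Soc.}, 14:45--47, 1982.

\bibitem{Sa} P.~Sarnak. Notes on thin matrix groups. In \emph{Thin groups and superstrong approximation}, MSRI Publ. 61, pages 343--362. Cambridge Univ. Press, 2014.

\bibitem{Su} H.~Sun. Non-LERFness of arithmetic hyperbolic manifold groups and mixed 3-manifold groups. \emph{Duke Math. J.}, 168:655--696, 2019.

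\bibitem{Vi} E.~B. Vinberg. Hyperbolic reflection groups. \emph{Russian Math. Surveys}, 40(1):31--75, 1985.

\end{thebibliography}
\end{document}
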